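\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\title{Singularities of linear systems in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Birkar's uniform lower bound for lc thresholds of linear systems of bounded degree in every characteristic $p$ larger than a constant depending only on the dimension. The bound is independent of $p$. The boundary need not be effective, which strengthens the theorem in characteristic zero as well. We deduce Ambro's conjecture, in the same characteristics, for Fano varieties with bounded volume and a birational anti-pluricanonical system of bounded index. The proof in characteristic $p$ uses no minimal model program, complements, vanishing theorem or resolution of singularities.
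\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

The ground field $k$ is always algebraically closed.

\medskip
\noindent{\bf\sffamily Lc thresholds of divisors of bounded degree.}
Birkar's proof of the Borisov--Alexeev--Borisov (BAB) conjecture rests on a statement about linear systems \cite[Theorem 1.8]{B2}. It says that on an $\epsilon$-lc pair of bounded degree, the lc thresholds of divisors of bounded degree stay away from zero. The difficulty is that the boundary can have many components, or complicated ones, with very small coefficients. Birkar handles this with the minimal model program (MMP) and his theory of complements \cite{B1}.

In characteristic $p$, boundedness is known for surfaces \cite{Al}, and threefolds in large characteristic are treated in \cite{J}. We have not found an analogue of Birkar's theorem in arbitrary dimension in the literature.

For an $\R$-divisor $D=\sum d_iD_i$ on a $d$-dimensional variety with a very ample divisor $A$, put $\|D\|=\sum|d_i|\,D_i\cdot A^{d-1}$.

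\begin{thm}\label{t-main}
There are numbers $p_0(d)$ and $t=t(d,r,\epsilon)>0$, for $d,r\in\mathbb N$ and $\epsilon>0$, with the following property. Suppose that
\begin{itemize}
\item the characteristic of $k$ is zero or greater than $p_0(d)$,
\item $X$ is normal and projective of dimension $d$,
\item $A$ is very ample on $X$ and $A^d\le r$,
\item $B$ is an $\R$-divisor, not necessarily effective, with $\|B\|\le r$,
\item $K_X+B$ is $\R$-Cartier and $(X,B)$ is sub-$\epsilon$-lc, and
\item $M$ is an $\R$-Cartier $\R$-divisor with $\|M\|\le r$.
\end{itemize}
Then every prime divisor $E$ over $X$ satisfies
$$
a(E,X,B)\ge t\,|\ord_EM|.
$$
In particular $\lct(X,B,|A|_\R)\ge t$.
\end{thm}

The number $p_0(d)$ depends on neither $r$ nor $\epsilon$. So in one fixed characteristic the theorem applies to varieties of arbitrarily large degree, and it does not follow from characteristic zero by spreading out. The proof gives an explicit, though large, $p_0(d)$. It does not give an explicit $t$.

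In characteristic zero and for $B\ge0$, the bound on $\lct(X,B,|A|_\R)$ is Birkar's theorem. His argument needs effectivity, and as far as we know the case of arbitrary $B$ is new there too. The negative part of $B$ may be as complicated as the positive part.

\medskip
\noindent{\bf\sffamily Lc thresholds on Fano varieties.}
Ambro \cite{Am} conjectured that the $\alpha$-invariants of $\epsilon$-lc weak log Fano pairs of given dimension have a positive lower bound. In characteristic zero this is \cite[Theorem 1.6]{B2}. We prove it in characteristic $p$ under two further hypotheses.

\begin{thm}\label{t-fano}
Given $d,m\in\mathbb N$ and $\epsilon,\nu>0$, there is $t>0$ with the following property. Suppose that
\begin{itemize}
\item the characteristic of $k$ is greater than $p_0(d)$,
\item $(X,B)$ is a projective $\epsilon$-lc pair of dimension $d$,
\item $L=-(K_X+B)$ is nef and big, and
\item $|-mK_X|$ defines a birational map and $\vol(-K_X)\le\nu$.
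\end{itemize}
Then $\lct(X,B,|L|_\R)\ge t$.
\end{thm}

In characteristic zero, the last two conditions are established for $\epsilon$-lc weak Fano varieties in \cite{B1}, assuming BAB in lower dimension. The threshold bound is then the remaining input to BAB.

These results fall short of BAB in positive characteristic. We do not remove the conditions just mentioned, and we do not pass from thresholds to boundedness. We also do not treat the primes $p\le p_0(d)$; Remark \ref{r-small} shows where the argument stops.

\medskip
\noindent{\bf\sffamily Valuations of bounded complexity.}
Both theorems come from Theorem \ref{t-complexity}. Roughly, it says that a threshold of bounded degree can be tested on valuations for which $d$ functions of bounded degree have algebraically independent initial forms. This is a uniform statement in the spirit of the conjecture of Jonsson and Musta\c t\u a \cite{JM}. In characteristic zero, a weak form of that conjecture was proved by Xu \cite{X} using complements; see \cite{Z} for the strong form. Our statement also covers differences of linear systems, for which the function being minimised has no convexity.

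\medskip
\noindent{\bf\sffamily Sketch of the proof.}
Present the function field by a hypersurface, and let $R_m$ be the space of polynomial functions of degree at most $m$. For any valuation $v$, the initial forms of elements of $R_m$ span a space $W_m$ with $\dim W_m=\dim R_m$.

Suppose that over a long range of degrees, ending at $\ell$, these spaces generate fields of the same transcendence degree $j<d$. Let $L=k(W_\ell)$. Since $W_\ell\subset L$ is large, the $L$-span of $W_{C\ell}$ has dimension bounded in terms of $d$ and $C$ alone. This is why $p_0$ does not depend on the degree.

A Jacobian derivation of small degree has an initial form $\delta$ which is $L$-linear and satisfies $\delta^p=0$. By the dimension bound, $\delta$ is nilpotent of bounded order on a space generating a subfield of bounded index. So it is $\partial/\partial T$ for a suitable variable $T$. Moving $v$ towards $T=\infty$ lowers the log discrepancy at speed $1$, while the value of a function of degree $m$ changes at speed $O(m/\ell)$. Hence $v$ cannot be extremal when $\ell$ is large.

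A descending induction on $j$ now produces extremal valuations of bounded complexity. These are monomial in bounded charts, and Dirichlet's approximation theorem finishes the proof.

Several ingredients are borrowed. Charts come from Knaf and Kuhlmann \cite{KK}. The description of log discrepancies in Lemma \ref{l-adapted} is that of Temkin's K\"ahler seminorm \cite{T}. Leading terms and slices of nilpotent derivations are standard tools of affine geometry \cite{F}. The Lipschitz estimate in Section 4 is a version of \cite{BFJ}, and the final lattice argument is modelled on the toric case \cite{BB,Am}.

\section{\bf Preliminaries}

\subsection{Pairs and valuations}
Let $X$ be normal with $K_X+B$ $\R$-Cartier. We call $(X,B)$ \emph{sub-$\epsilon$-lc} if $a(E,X,B)\ge\epsilon$ for every prime divisor $E$ on every normal birational model. We may assume $\epsilon\le1$.

Let $K/k$ be a function field of dimension $d$. Valuations of $K$ are trivial on $k$, and are real valued unless we say otherwise. We write $\bar f\in\gr_vK$ for the initial form of $f$, and $\bar K$ for the fraction field of $\gr_vK$. The valuation is \emph{Abhyankar} if $\bar K$ has transcendence degree $d$.

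Elements $f_1,\dots,f_j$ are \emph{$v$-independent} if their initial forms are algebraically independent. Equivalently, for every polynomial $Q$, the value $v(Q(f))$ is the least value of a monomial of $Q(f)$. This property passes to pointwise limits of valuations.

For a nonzero finite dimensional subspace $V\subset K$, let $v(V)$ be the least value of an element of $V$. It is attained on every basis. For an $\R$-Cartier divisor $D$ on a projective model, $v(D)$ is the value on local equations.

\subsection{Charts}
A \emph{chart} consists of a smooth affine variety $U$ with function field $K$, regular functions $u_1,\dots,u_d$, and an integer $\rho$, such that
\begin{itemize}
\item $du_1\wedge\dots\wedge du_d$ vanishes nowhere,
\item $Z=\{u_1=\dots=u_\rho=0\}$ is irreducible, and
\item $u_{\rho+1},\dots,u_d$ are invertible.
\end{itemize}
A \emph{monomial} is an invertible function on $U$ times $u_1^{\mu_1}\cdots u_\rho^{\mu_\rho}$, with $\mu\in\Z^\rho$.

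A valuation, with values in any ordered group, is \emph{monomial} in the chart if its centre is the generic point of $Z$ and $\bar u_1,\dots,\bar u_\rho$ are algebraically independent over $k(Z)$. Then $\bar K=k(Z)(\bar u_1,\dots,\bar u_\rho)$. Under this identification, the initial form of a monomial is the same for all such valuations.

For $\alpha\in\R_{>0}^\rho$ there is a unique monomial valuation $w_\alpha$ with $w_\alpha(u_i)=\alpha_i$. Each function $\alpha\mapsto w_\alpha(f)$ is piecewise linear and extends continuously to $\R^\rho_{\ge0}$. The limits, again denoted $w_\alpha$, are monomial valuations along larger strata. If $\alpha\in\Z^\rho_{\ge0}$ is nonzero, then $w_\alpha$ is a positive integer multiple of some $\ord_E$.

\begin{lem}\label{l-kk}
Let $v$ be an Abhyankar valuation with values in any ordered group, and let $S\subset K^\times$ be finite. There is a chart in which $v$ is monomial and all elements of $S$ are monomials.
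\end{lem}

\begin{proof}
Let $\rho$ be the rational rank of $v$. Add to $S$ a set of $\rho$ elements with linearly independent values, and invert the elements of negative value. By \cite[Theorem 1.1]{KK}, $v$ is centred at a smooth point of codimension $\rho$ on some model, where each element of $S$ is a unit times a monomial in regular parameters $u_1,\dots,u_\rho$. The separability hypothesis of that theorem holds because $k$ is perfect.

The values of the $u_i$ are linearly independent, so $v$ is monomial. Add units lifting a separating transcendence basis of the residue field, and shrink the model.
\end{proof}

\subsection{Log discrepancies of forms}
Write $\dlog f=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_d}{f_d}$. We say that $f_1,\dots,f_d$ is \emph{adapted} to $v$ if the initial forms are a separating transcendence basis of $\bar K$.

\begin{lem}\label{l-adapted}
Let $v$ be Abhyankar, with values in any ordered group. Adapted systems exist, and each adapted system $u$ has the following properties.
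\begin{enumerate}
\item It is a separating transcendence basis of $K$. The derivations $\theta_i=u_i\,\partial/\partial u_i$ do not decrease $v$, and they induce $\bar u_i\,\partial/\partial\bar u_i$ on $\gr_vK$.
\item For all $f_1,\dots,f_d\in K^\times$ we have $v(\dlog f/\dlog u)\ge0$, with equality exactly when $f$ is adapted.
\end{enumerate}
\end{lem}

\begin{proof}
First let $u$ be the coordinates of a chart in which $v$ is monomial. Each element of $\mathcal O_{U,Z}$ is a finite sum of units times distinct products $u^\mu$, and (1) follows by differentiating such a sum.

The matrix $(\theta_if_l/f_l)$ has entries of nonnegative value. Its reduction is the corresponding matrix for the initial forms. This proves (2). If $f$ is adapted, the matrix is invertible over the valuation ring, so (1) and (2) carry over to $f$.
\end{proof}

For a nonzero rational $d$-form $\omega$ we put
$$
A_\omega(v)=v(\omega/\dlog u)=\max_f\,v(\omega/\dlog f),
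$$
where $u$ is adapted. If $K_X=\Div\omega$, then
$$
a(E,X,B)=A_\omega(\ord_E)-\ord_E(K_X+B).
$$

In Lemma \ref{l-kk} we can also make $\omega/\dlog u$ a monomial. Indeed, take an adapted system $f$, and put the $f_i$ and $\omega/\dlog f$ into $S$. Then $\dlog f/\dlog u$ is a unit along $Z$, and we shrink $U$. In such a chart, $A_\omega(w_\alpha)$ is linear in $\alpha\in\R^\rho_{\ge0}$.

A nonzero derivation $D=\sum a_i\theta_i$ raises values by at least $\gamma=\min v(a_i)$. It induces a nonzero derivation of $\gr_vK$, homogeneous of degree $\gamma$, which we call its \emph{initial form}.

\subsection{Hypersurface models}\label{ss-models}
A \emph{model of degree $e$} is an irreducible polynomial $P\in k[x_1,\dots,x_d,y]$ of total degree $e$, monic of degree $e$ in $y$, with $P_y=\partial P/\partial y\ne0$. A general linear projection of a projective variety of degree $e$ gives such a model.

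Let $R=k[x,y]/(P)$ and let $K$ be its fraction field. Let $R_m\subset R$ be the image of the polynomials of degree at most $m$. Then $h(m)=\dim R_m=\sum_{i<e}\binom{m-i+d}{d}$ for $m\ge e$. Hence
\begin{equation}\label{e-hilb}
\frac{e\,(m/2)^d}{d!}\le h(m)\le\frac{e\,(2m)^d}{d!}
\quad\text{and}\quad h(m)\ge2d
\qquad\text{for } m\ge2e+d.
\end{equation}

Put $dx=dx_1\wedge\dots\wedge dx_d$ and $\omega=dx/P_y$. The bracket
$$
\{f_1,\dots,f_d\}=df_1\wedge\dots\wedge df_d/\omega
$$
is, up to sign, the Jacobian determinant of $f_1,\dots,f_d,P$. So it lies in $R_{m_1+\dots+m_d+e}$ when $f_i\in R_{m_i}$.

The \emph{complexity} of an Abhyankar valuation $v$ is the least $m$ such that $R_m$ contains $d$ elements that are $v$-independent.

A \emph{potential of degree at most $\Lambda$} is a function on valuations of the form
$$
\varphi(v)=\sum_i\lambda_i\,v(V_i),\qquad 0\ne V_i\subset R_{m_i},\quad m_i\ge1,\quad\sum_i|\lambda_i|m_i\le\Lambda.
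$$
The sum is finite, and the real numbers $\lambda_i$ may have either sign.

We measure the size of an Abhyankar valuation by
$$
N(v)=A_\omega(v)+\psi(v),\qquad\psi(v)=v(P_y)-(d+1)\,v(R_1).
$$
The potential $\psi$ has degree at most $e+d+1$.

\begin{lem}\label{l-izumi}
If $v$ is Abhyankar and $0\ne g\in R_m$, then $|v(g)|\le2emN(v)$. In particular $N(v)>0$ for nontrivial $v$, and $|\varphi|\le2e\Lambda N$ for a potential of degree at most $\Lambda$.
\end{lem}

\begin{proof}
Put $\sigma=-v(R_1)$. Since $P$ is monic, $\sigma=\max(0,-v(x_1),\dots,-v(x_d))$. Let $u$ be the restriction of $v$ to $k(x)$. Its log discrepancy on $\PP^d$ is $A_{dx}(u)+(d+1)\sigma$. This is at most $N(v)$, by the formula for $A_{dx}$ as a maximum.

An effective $\Q$-divisor of multiplicity at most $1$ at every point of a smooth variety is lc in any characteristic. To see this, blow up the successive centres of a divisor; the multiplicities of the strict transform do not increase. Applying this on $\PP^d$ gives
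$$
u(Q)+m\sigma\le mN(v)\qquad\text{for } 0\ne Q\in k[x],\ \deg Q\le m.
$$
We get this first for divisorial $u$, and then for all Abhyankar $u$ by continuity in a chart. In particular $\sigma\le N(v)$, so $v(g)\ge-mN(v)$.

The norm of $g$ is a polynomial of degree at most $em$. By the Cayley--Hamilton theorem it equals $gg'$ with $g'\in R_{(e-1)m}$. Hence $v(g)\le emN(v)+(e-1)m\sigma$.
\end{proof}

\subsection{Bounded charts}

\begin{lem}\label{l-charts}
Given $d,e,m,s$, there is $m_1$, independent of $k$, with the following property. Consider a model of degree $e$, a nontrivial valuation $v$ of complexity at most $m$, and nonzero $h_1,\dots,h_s\in R_m$. Then there is a chart such that
\begin{itemize}
\item $v$ is monomial in the chart,
\item each $u_i$ is a quotient of two elements of $R_{m_1}$, and
\item $h_1,\dots,h_s$ and $\omega/\dlog u$ are monomials whose exponents have absolute value at most $m_1$.
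\end{itemize}
\end{lem}

\begin{proof}
Suppose not. Take a sequence of examples, the $i$-th of which admits no such chart with $m_1=i$. In each example choose $v$-independent $f_1,\dots,f_d\in R_m$.

Pass to the ultraproduct along a nonprincipal ultrafilter. We obtain an algebraically closed field $k^*$ and a model of degree $e$ over it. Its function field carries a valuation $v^*$ with values in an ultrapower of $\R$. The elements $f^*_l$ are $v^*$-independent, so $v^*$ is Abhyankar. Choose a chart for $v^*$ in which the $f_l^*$, the $h_l^*$ and $\omega/\dlog u$ are monomials.

The chart, its birational identification with the model, and these monomial expressions involve finitely many polynomials. By \L o\'s's theorem they specialise to almost all of the examples, with fixed degrees and exponents. Also, for almost all examples, $v$ is nonnegative on the generators of $\mathcal O(U)$ and positive on $u_1,\dots,u_\rho$. So its centre is a point $z\in Z$.

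The $f_l$ are monomials, so their initial forms lie in $k(z)(\bar u_1,\dots,\bar u_\rho)$. This field therefore has transcendence degree $d$. It follows that $z$ is the generic point of $Z$, and that $\bar u_1,\dots,\bar u_\rho$ are algebraically independent over $k(Z)$. Thus $v$ is monomial, a contradiction.
\end{proof}

\section{\bf A direction in which the log discrepancy drops}

Fix a model of degree $e$ and an Abhyankar valuation $v$. Let $W_m\subset\bar K$ be the $k$-span of the initial forms of elements of $R_m$. Then
$$
\dim W_m=h(m),\qquad W_mW_{m'}\subset W_{m+m'},
$$
and $\bar K$ is the fraction field of $\bigcup W_m$. An element of $\bar K$ has \emph{height at most $m$} if it is a quotient of two elements of $W_m$. Put $c_0=2\cdot6^d\,d!$.

\begin{lem}\label{l-bezout}
\leavevmode
\begin{enumerate}
\item Let $z_1,\dots,z_d\in\bar K$ be algebraically independent, of heights at most $m_1,\dots,m_d$. Then $[\bar K:k(z)]\le3^de\prod m_i$.
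\item Let $\ell\ge2e+d$, and let $L=k(W_\ell)$ have transcendence degree $j$. Let $z_1,\dots,z_{d-j}$ be algebraically independent over $L$, of heights at most $m_1,\dots,m_{d-j}$. Then
$$
[\bar K:L(z)]\le c_0\prod_i(m_i/\ell).
$$
\item For $\ell$ and $L$ as in (2), and every $m$,
$$
\dim_L(L\cdot W_m)\le\bigl(4(m+\ell)/\ell\bigr)^d.
$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $z_i=a_i/b_i$ with $a_i,b_i\in W_{m_i}$. Choose a basis of $\bar K$ over $k(z)$ inside some $W_c$. For large $M$, multiply this basis by the products $\prod a_i^{l_i}b_i^{J_i-l_i}$, where $0\le l_i\le J_i=\lfloor M/m_i\rfloor$. The resulting elements of $W_{c+dM}$ are linearly independent over $k$. Thus
$$
[\bar K:k(z)]\,M^d/\textstyle\prod m_i\le h(c+dM).
$$
Let $M\to\infty$ and use $d^d/d!\le3^d$.

(2) The space $W_\ell$ defines a nondegenerate $j$-dimensional subvariety of $\PP^{h(\ell)-1}$ with function field $L$. Its degree is at least $h(\ell)-j\ge h(\ell)/2$. So general $g_1,\dots,g_j\in W_\ell$ satisfy $[L:k(g)]\ge h(\ell)/2$. Now
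$$
[\bar K:L(z)]\cdot[L:k(g)]=[\bar K:k(g,z)],
$$
and we apply (1) and \eqref{e-hilb}.

(3) Take elements of $W_m$ that are linearly independent over $L$, and multiply them by a $k$-basis of $W_\ell\subset L$. The products are linearly independent over $k$ and lie in $W_{m+\ell}$. So the dimension is at most $h(m+\ell)/h(\ell)$.
\end{proof}

The bounds in (2) and (3) do not involve $e$. The next result is the main step of the paper.

\begin{prop}\label{p-direction}
Given $d,C\in\mathbb N$, put
\begin{gather*}
q=(4(dC+2))^d,\qquad G=dq,\qquad C'=c_0\,(q(dC+1))^d,\\
p_1=\max\{C',\,c_0(2CG)^d\}.
\end{gather*}
Suppose that
\begin{itemize}
\item $k$ has characteristic $p>p_1$,
\item $\ell\in\mathbb N$ and $\ell_0=\lfloor\ell/G\rfloor\ge2e+d$,
\item $k(W_{\ell_0})$ and $k(W_\ell)$ have the same transcendence degree $j$, where $1\le j<d$, and
\item $v$ has complexity at most $C\ell$.
\end{itemize}
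Let $S\subset R\setminus\{0\}$ be finite. Then for all small $s>0$ there is an Abhyankar valuation $v_s$ such that:
\begin{enumerate}
\item $A_\omega(v_s)=A_\omega(v)-s$;
\item $|v_s(g)-v(g)|\le sC'm/\ell$ for $g\in S\cap R_m$;
\item if $b_1,\dots,b_j\in S\cap R_\ell$ and $f\in S\cap R_{C\ell}$ are jointly $v$-independent, then they are jointly $v_s$-independent.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L=k(W_\ell)$, $L_0=k(W_{\ell_0})$ and $n=d-j$.

\medskip
\emph{Step 1. An adapted system of controlled degree.}
Choose $g_1,\dots,g_j\in R_{\ell_0}$ whose initial forms are a separating transcendence basis of $L_0$. Choose $f_1,\dots,f_n\in R_{C\ell}$ whose initial forms are algebraically independent over $L$. By Lemma \ref{l-bezout}(2),
$$
[\bar K:L_0(\bar f)]\le c_0(2CG)^n<p.
$$
So this extension is separable and $(g,f)$ is adapted to $v$. In particular $L$ is separable over $k(\bar g)$. The bracket $J=\{g_1,\dots,g_j,f_1,\dots,f_n\}$ is nonzero and lies in $R_{dC\ell}$.

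\medskip
\emph{Step 2. A derivation of small degree.}
Renumber the $x_i$ so that $g_1,\dots,g_j,x_{j+1},\dots,x_d$ is a separating transcendence basis of $K$. Define
$$
D(\,\cdot\,)=\{g_1,\dots,g_j,x_{j+1},\dots,x_{d-1},\,\cdot\,\},
$$
and let $\delta\ne0$ be the initial form of $D$. We have $D(R_m)\subset R_{m+d\ell_0}$, so
$$
\delta(W_m)\subset W_{m+d\ell_0}.
$$
Since $\delta$ kills the $\bar g_i$, it kills $L$.

The element $J_0=D(x_d)$ is nonzero and lies in $R_\ell$, so $\bar J_0\in L$. The derivation $D/J_0$ is a partial derivative for the basis above, so its $p$-th power vanishes. Hence the same holds for its initial form $\delta/\bar J_0$. Since $\delta(\bar J_0)=0$, we conclude that $\delta^p=0$.

\medskip
\emph{Step 3. A small $\delta$-stable space.}
Consider the increasing $L$-vector spaces
$$
\sum_{l\le i}L\cdot\delta^l(W_{dC\ell}),\qquad 0\le i\le q.
$$
Since $qd\ell_0\le\ell$, they all lie in $L\cdot W_{(dC+1)\ell}$. That space has dimension at most $q$, by Lemma \ref{l-bezout}(3). So two consecutive terms agree.

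The chain thus stabilises at a $\delta$-stable space $V\supset W_{dC\ell}$ with $\dim_LV\le q$. The operator $\delta$ is $L$-linear and nilpotent, hence $\delta^q(V)=0$. Moreover, every $\delta^l(w)$ with $w\in W_{dC\ell}$ lies in $W_{(dC+1)\ell}$.

\medskip
\emph{Step 4. A slice for $\delta$.}
Some $\delta(\bar f_i)$ is nonzero, because $(g,f)$ is adapted and $\delta\ne0$. So there is $z=\delta^l(\bar f_i)$ with $\delta z\ne0$ and $\delta^2z=0$. The element $T=z/\delta z$ is homogeneous and $\delta T=1$. For $w\in V$ put
$$
w^\flat=\sum_{i<q}\frac{(-T)^i}{i!}\,\delta^iw.
$$
This makes sense because $p>q$, and we have
\begin{equation}\label{e-taylor}
\delta(w^\flat)=0,\qquad w=\sum_{i<q}\frac{T^i}{i!}\,(\delta^iw)^\flat.
\end{equation}

Let $K_1$ be the field generated over $L$ by all the $w^\flat$. It is generated over $L$ by the elements $(\delta^lw)^\flat$ with $w\in W_{dC\ell}$ homogeneous. These are homogeneous. Clearing the denominator $(\delta z)^{q-1}$ shows that they have height at most $q(dC+1)\ell$.

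Suppose $K_1$ had transcendence degree $d$. Then Lemma \ref{l-bezout}(2) would give $[\bar K:K_1]\le C'<p$. As $\delta$ kills $K_1$, it would be zero. So the transcendence degree of $K_1$ is at most $d-1$.

On the other hand $L(\bar f)\subset K_1(T)$, by \eqref{e-taylor}. Therefore $K_1$ has transcendence degree $d-1$, the element $T$ is transcendental over $K_1$, and
$$
[\bar K:K_1(T)]\le c_0C^n<p.
$$
On $K_1(T)$ we have $\delta=\partial/\partial T$. Every element of $V$ is a polynomial in $T$ of degree less than $q$.

\medskip
\emph{Step 5. The initial form of $\omega$.}
Choose a separating transcendence basis $y_2,\dots,y_d$ of $K_1$ consisting of homogeneous elements. Lift $T,y_2,\dots,y_d$ to $u_1,\dots,u_d\in K$. This system is adapted to $v$. Put $c=\omega/\dlog u$, so that $A_\omega(v)=v(c)$.

The $\bar g_i$ lie in $K_1$, and the $\bar f_i$ are polynomials in $T$ of degree less than $q$. So the Jacobian of $(\bar g,\bar f)$ with respect to $(T,y)$ is a polynomial $Q\in K_1[T]$ of degree less than $dq$. From the definition of $J$ we get
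$$
\bar c=\frac{Q}{\bar J}\cdot T\,y_2\cdots y_d.
$$
Here $\bar J\in V$ is a polynomial in $T$ of degree less than $q$.

Write $D=\sum a_i\theta_i$ with $\theta_i=u_i\,\partial/\partial u_i$. The contraction of $\omega$ with $D$ is
$$
\pm\,dg_1\wedge\dots\wedge dg_j\wedge dx_{j+1}\wedge\dots\wedge dx_{d-1},
$$
which is closed. This says that $\sum\theta_i(ca_i)=0$.

Since $\delta=\partial/\partial T$, we have $\bar a_1=1/T$ and $v(a_i)>v(a_1)$ for $i>1$. Taking leading terms gives $\partial(\bar c/T)/\partial T=0$. Thus $Q/\bar J\in K_1(T^p)$. Its degree in $T$ is less than $dq<p$, so $Q/\bar J\in K_1$. We have shown that
\begin{equation}\label{e-c}
\bar c\in K_1^\times\cdot T.
\end{equation}

\medskip
\emph{Step 6. The point $T=\infty$.}
Extend the valuation $-\deg_T$ of $K_1(T)$ to a $\Q$-valued valuation $\xi$ of $\bar K$. By \eqref{e-c}, $\xi(\bar c)=-1$. We claim that
\begin{equation}\label{e-slope}
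|\xi(w)|\le C'm/\ell\qquad\text{for } 0\ne w\in W_m.
\end{equation}
If $\xi(w)\ne0$, then $w$ is transcendental over $K_1$ and $|\xi(w)|\le[\bar K:K_1(w)]$. Choose $n-1$ of the generators from Step 4 that are algebraically independent over $L$. Lemma \ref{l-bezout}(2), applied to these together with $w$, proves the claim.

Let $\Gamma$ be the value group of $v$. The group $\operatorname{Hom}(\Gamma,k^\times)$ acts on $\bar K$ through the grading. It preserves $K_1(T)$ and $\deg_T$, so it permutes the finitely many extensions of $-\deg_T$. The group is divisible, hence it fixes $\xi$. Thus the $\xi$-value of an element of $\gr_vK$ is the least $\xi$-value of its homogeneous components.

Define a valuation $v^\xi$ of $K$, with values in $\R\times\Q$ ordered lexicographically, by
$$
v^\xi(g)=(v(g),\xi(\bar g)).
$$
By the previous paragraph its graded ring is $\gr_\xi\gr_vK$. The fraction field of this ring is an extension of $K_1(T)$ of degree at most $[\bar K:K_1(T)]<p$. So $v^\xi$ is Abhyankar and $u$ is adapted to it.

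\medskip
\emph{Step 7. The valuations $v_s$.}
Choose a chart for $v^\xi$ in which $c$, the $u_i$ and the elements of $S$ are monomials. Let $(\alpha_i,\beta_i)$ be the values of its parameters. For small $s>0$ the vector $\alpha+s\beta$ has positive entries, and we put $v_s=w_{\alpha+s\beta}$. Every monomial $g$ satisfies
$$
v_s(g)=v(g)+s\,\xi(\bar g),
$$
and has the same initial form for $v_s$ as for $v^\xi$. Hence $u$ is adapted to $v_s$, and
$$
A_\omega(v_s)=v_s(c)=A_\omega(v)-s.
$$
This is (1), and (2) follows from \eqref{e-slope}.

For (3), note that $\bar b_i\in K_1$ and $\bar f\in K_1[T]$. Their initial forms for $v^\xi$ are the $\bar b_i$ and the leading term of $\bar f$ in $T$. That leading term either equals $\bar f$ or is transcendental over $K_1$. In both cases independence is preserved.
\end{proof}

\begin{rem}\label{r-small}
In small characteristic a nilpotent vector field need not come from a polynomial variable. Consider the conic $\lambda Z^2+T^2+Z=0$ over $k(\lambda)$ in characteristic $2$. It carries the derivation $\partial/\partial T$, whose square is zero and which preserves $dT\wedge d\lambda$. This form has only a logarithmic pole at the point at infinity, which is inseparable. We do not know whether such curves can occur in $\bar K$ when $\ell$ is large.
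\end{rem}

\section{\bf Valuations of bounded complexity}

Define $C_d=1$ and, for $j=d-1,\dots,1$, define $C_j=CG$, where $C=2C_{j+1}$ and $G$ is the constant of Proposition \ref{p-direction} for this $C$. Let $p_0(d)$ be the largest of the corresponding numbers $p_1$, and put $p_0(1)=1$. In this section $k$ has characteristic greater than $p_0(d)$, and all valuations called $v$ or $w$ are nontrivial and Abhyankar.

\begin{thm}\label{t-complexity}
Given $d,e,\Lambda$, there is $m_*$ with the following property. Let $\varphi$ be a potential of degree at most $\Lambda$ on a model of degree $e$, and suppose $\varphi(v)\ge N(v)/2$. Then there is a valuation $w$ of complexity at most $m_*$ such that
$$
\frac{\varphi(w)}{N(w)}\ge\frac{\varphi(v)}{N(v)}.
$$
\end{thm}

\begin{proof}
Write $\lambda(w)=\varphi(w)/N(w)$. Fix an integer $m_0\ge2e+d$ which exceeds $4C'(\Lambda+e+d+1)$ for each of the constants $C'$ attached to the $C$ above. We prove the following statement by descending induction on $j$.

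\begin{quote}
$(*)_j$ Let $m\ge m_0$ and $\lambda(v)\ge1/2$. Let $b_1,\dots,b_j\in R_m$ be $v$-independent. Then there is $w$, of complexity at most $C_jm$, such that $\lambda(w)\ge\lambda(v)$ and the $b_i$ are $w$-independent.
\end{quote}

The statement $(*)_d$ is trivial. Since $\dim W_1\ge2$, the space $R_1$ always contains one $v$-independent element. So $(*)_1$ gives the theorem with $m_*=C_1m_0$. Now assume $(*)_{j+1}$, and put $C=2C_{j+1}$.

\medskip
\emph{Step 1. The least degree of a new independent element.}
Let $\mathcal V$ be the set of $w$ for which $\lambda(w)\ge\lambda(v)$ and the $b_i$ are $w$-independent. Let $\ell\ge m$ be the least integer such that, for some $w\in\mathcal V$ and some $f\in R_{\ell+1}$, the elements $b_1,\dots,b_j,f$ are $w$-independent. Let $\mathcal V'\subset\mathcal V$ be the set of those $w$ which admit such an $f$. Let $\mathcal V''\subset\mathcal V'$ consist of its members of complexity at most $C\ell$.

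By $(*)_{j+1}$, for each $w\in\mathcal V'$ there is $w'\in\mathcal V''$ with $\lambda(w')\ge\lambda(w)$. If $\ell<Gm$, this proves $(*)_j$. So assume $\ell\ge Gm$. We will reach a contradiction.

\medskip
\emph{Step 2. The function $\lambda$ has a maximum on $\mathcal V'$.}
It is enough to find a maximum on $\mathcal V''$. For $w\in\mathcal V''$, apply Lemma \ref{l-charts} to the following elements:
\begin{itemize}
\item the $b_i$ and a corresponding $f\in R_{\ell+1}$,
\item $d$ elements of $R_{C\ell}$ that are $w$-independent, and
\item fixed bases of the subspaces occurring in $\varphi$ and $\psi$.
\end{itemize}
The number and the degrees of these elements are bounded independently of $w$, since $\varphi$ is fixed.

On the closed cone of the chart, $\varphi$ and $N$ are piecewise linear functions determined by the exponents, and $N$ is positive away from the origin. So $\lambda$ attains a maximum on the cone. Only finitely many systems of exponents occur as $w$ varies, so only finitely many numbers arise as such maxima.

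The two independence conditions hold on the open cone, because the initial forms of monomials do not change there. They hold on its closure by continuity. Thus each of these maxima is attained at a member of $\mathcal V''$. The largest of them is the maximum we want.

\medskip
\emph{Step 3. The maximum can be improved.}
Let $w\in\mathcal V''$ be a maximiser, and form the spaces $W_i$ with respect to $w$. By the minimality of $\ell$, the field $k(W_\ell)$ has transcendence degree $j$. So does $k(W_{\lfloor\ell/G\rfloor})$, because $\lfloor\ell/G\rfloor\ge m$.

Apply Proposition \ref{p-direction} with $S$ the set of elements listed in Step 2. By the choice of $m_0$, for small $s>0$ we get
$$
0<N(w_s)\le N(w)-s/2,\qquad\varphi(w_s)>\varphi(w)-s/4.
$$
Since $\lambda(w)\ge1/2$, this gives $\varphi(w_s)>\lambda(w)N(w_s)$. The elements $b_1,\dots,b_j,f$ remain independent, so $w_s\in\mathcal V'$. This contradicts the maximality of $\lambda(w)$.
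\end{proof}

\begin{thm}\label{t-uniform}
Given $d,e,\Lambda$ and $\epsilon\in(0,1]$, there is $\tau>0$ with the following property. Let $\varphi_0$ be a potential of degree at most $\Lambda$ on a model of degree $e$, and put $a=A_\omega-\varphi_0$. If $a(\ord_E)\ge\epsilon$ for every prime divisor $E$ over the model, then $a(v)\ge\tau N(v)$ for every $v$.
\end{thm}

\begin{proof}
We have $a=N-\varphi$, where $\varphi=\varphi_0+\psi$ has bounded degree. We may assume $a(v)\le N(v)/2$. By Theorem \ref{t-complexity}, we may then assume that $v$ has bounded complexity.

Take a chart as in Lemma \ref{l-charts}, with no extra elements $h_i$. Its constant $m_1$ depends only on $d,e,\Lambda$. Write $v=w_\alpha$, rescaled so that $N(v)=1$.

We first bound the slopes of $\beta\mapsto w_\beta(g)$ for $0\ne g\in R_m$. At a point $\beta$ with linearly independent coordinates over $\Q$, the initial form of $g$ is $c\,\bar u^\mu$ with $c\in k(Z)$, and the gradient is $\mu$. The order along $\bar u_i$ is a discrete valuation of $\bar K$ that is trivial on $k(\bar u_l:l\ne i)$. So if $\mu_i\ne0$, Lemma \ref{l-bezout}(1) gives
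$$
|\mu_i|\le[\bar K:k(\bar g,\bar u_l:l\ne i)]\le3^de\,m\,m_1^{d-1}.
$$
Also $A_\omega(w_\beta)$ is linear in $\beta$, with coefficients bounded by $m_1$. Therefore $a(w_\beta)$ and $N(w_\beta)$ are $\kappa$-Lipschitz on $\R^\rho_{\ge0}$ for the sup norm, where $\kappa$ depends only on $d,e,\Lambda$. In particular $|\alpha|\ge1/\kappa$.

Fix an integer $Q\ge\max\{1,2\kappa/\epsilon\}$. By Dirichlet's theorem there are an integer $1\le q\le Q^d$ and a vector $\beta\in\Z^\rho$ with $|q\alpha-\beta|<1/Q$. This $\beta$ is nonnegative and nonzero. So $w_\beta$ is a positive integer multiple of some $\ord_E$, and
$$
\epsilon\le a(w_\beta)\le q\,a(v)+\kappa/Q\le Q^da(v)+\epsilon/2.
$$
We can take $\tau=\epsilon/(2Q^d)$.
\end{proof}

\section{\bf Proof of main results}

It remains to express orders along divisors as potentials. For a model of degree $e$, let $X_0$ be the normalisation of the projective closure of $\{P=0\}$. Let $\pi\colon X_0\to\PP^d$ be the finite projection, and let $H$ be the pullback of the hyperplane at infinity. Degrees and the norm $\|\cdot\|$ on $X_0$ are taken with respect to $H$.

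\begin{lem}\label{l-poles}
Let $Z\ge0$ be an integral divisor of degree $n$ on $X_0$, and let $V\subset H^0(X_0,Z)$ be a nonzero subspace. Then $v\mapsto v(V)$ is a potential of degree at most $2(n+e)$.
\end{lem}

\begin{proof}
Let $F\in k[x]$ be the dehomogenised equation of the degree $n$ divisor $\pi_*Z$. Since $\pi^*\pi_*Z\ge Z$, we have $FV\subset H^0(X_0,nH)$.

By Euler's lemma on the conductor, the derivative $P_y$ multiplies the normalisation of the homogeneous coordinate ring of the hypersurface into that ring. So $P_yFV\subset R_{n+e}$. Finally, $v(V)=v(P_yFV)-v(P_yF)$.
\end{proof}

\begin{lem}\label{l-cartier}
There is $c$, depending only on $d$ and $e$, such that for every $\R$-Cartier divisor $D$ on $X_0$ the function $v\mapsto v(D)$ is a potential of degree at most $c\,\|D\|$.
\end{lem}

\begin{proof}
The divisor $D$ is a convex combination of $\Q$-Cartier $\Q$-divisors of norm at most $2\|D\|$. After clearing denominators we may assume that $D$ is Cartier and nonzero. Let $D^-$ be its negative part. Then $D$ is the difference of the effective Cartier divisors $D+\pi^*\pi_*D^-$ and $\pi^*\pi_*D^-$. So we may also assume $D>0$, say of degree $n$.

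By de Jong's theorem \cite{dJ}, there is a generically finite surjection $\phi\colon Y\to X_0$ from a smooth projective variety. Noetherian induction on the space of polynomials $P$ over $\Z$ lets us choose it, together with an effective very ample divisor $A_Y$, so that $(A_Y+\phi^*H)^d$ is bounded in terms of $d$ and $e$.

The divisor $nH-D$ is linearly equivalent to the effective Cartier divisor $\pi^*\pi_*D-D$. Hence $n'=\phi^*D\cdot A_Y^{d-1}$ is at most a bounded multiple of $n$.

The divisor $n'A_Y-\phi^*D$ is base point free. Indeed, given a point of $Y$, take a general linear projection to $\PP^d$. It is \'etale at the point, and the rest of the fibre avoids $\phi^*D$. The pullback of the image of $\phi^*D$ then agrees with $\phi^*D$ near the point.

Put $V_1=H^0(Y,n'A_Y-\phi^*D)$ and $V_2=H^0(Y,A_Y)$. Every extension $v'$ of $v$ to $k(Y)$ satisfies
$$
v(D)=v'(V_1)-n'v'(V_2).
$$
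For $f\in k(Y)^\times$ we have $v(\Nm f)=\sum_{v'}n_{v'}v'(f)$, where the local degrees $n_{v'}$ add up to $\deg\phi$. Let $V_i'\subset K$ be the span of the norms of the elements of $V_i$. Taking $f\in V_i$ general shows that $v(V_i')=\sum n_{v'}v'(V_i)$. Therefore
$$
(\deg\phi)\,v(D)=v(V_1')-n'v(V_2').
$$
The poles of $V_1'$ are bounded by $n'\phi_*A_Y$, and those of $V_2'$ by $\phi_*A_Y$. Now apply Lemma \ref{l-poles}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Suppose first that the characteristic is greater than $p_0(d)$. A general projection gives a model of degree $e=A^d\le r$ with $X_0=X$ and $H\sim A$.

Take $K_X=\Div(dx)$. Then $K_X+(d+1)H$ is the ramification divisor of $\pi$. It is effective and bounded above by $\Div(P_y)+(e-1)H$. Hence $\|K_X\|\le e(e+d)$.

By Lemma \ref{l-cartier}, the function $\varphi_0(v)=v(K_X+B)-v(P_y)$ is a potential whose degree is bounded in terms of $d$ and $r$. We have $a(E,X,B)=(A_\omega-\varphi_0)(\ord_E)$. Theorem \ref{t-uniform} therefore gives
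$$
a(E,X,B)\ge\tau N(\ord_E).
$$
Lemmas \ref{l-cartier} and \ref{l-izumi} give $|\ord_EM|\le2ecr\,N(\ord_E)$. This proves the inequality, with a constant $t$ independent of the characteristic. Every member of $|A|_\R$ has norm $A^d\le r$, so the last assertion follows.

In characteristic zero, take a log resolution of $X$, $B$ and $M$. Spread out all the data over a finitely generated ring, and pass to a general geometric closed fibre of characteristic greater than $p_0(d)$. The hypotheses are preserved, since the sub-$\epsilon$-lc condition can be read off on the log resolution. The conclusion says that $(X,B+tM)$ and $(X,B-tM)$ are sub-lc. This can also be read off on the log resolution, so it lifts back to characteristic zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fano}]
In this proof, ``bounded'' means bounded in terms of $d,m,\nu$.

\medskip
\emph{Step 1. A model of bounded degree.}
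Project the image of the map defined by $|-mK_X|$ generically. We obtain a model of degree $e\le m^d\nu$, and a divisor $S\in|-mK_X|$ with $x_1,\dots,x_d,y\in H^0(X,S)$. Take $K_X=\Div(dx)$. Then $K_X\ge-(d+1)S$, so
$$
L=-(K_X+B)\le(d+1)S.
$$

Let $g\in H^0(X,jS)$ be nonconstant. Choose a normal projective model dominating $X$ and $X_0$ on which $g$ is a morphism to $\PP^1$. Let $F$ be the polar divisor of $g$ there. Both $F$ and the pullback of $H$ are nef, and the pushdown of $jH+F$ to $X$ is at most $2jS$. Hence
$$
j^{d-1}F\cdot H^{d-1}\le(jH+F)^d\le(2j)^d\vol(S).
$$
So the polar divisor of $g$ on $X_0$ has degree at most a bounded multiple of $j$. Apply this to a general $g$ and use Lemma \ref{l-poles}. It follows that for every nonzero subspace $V\subset H^0(X,jS)$, the function $v(V)/j$ is a potential of bounded degree.

\medskip
\emph{Step 2. The log discrepancies of $(X,B)$.}
Write $L=A'+E'$ with $A'$ ample and $E'\ge0$. For $i\ge1$ the divisor $L-E'/i$ is ample. It is a convex combination of ample $\Q$-divisors $L'\le(d+2)S$.

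If $jL'$ is very ample, then $v(L')=-v(H^0(X,jL'))/j$. By Step 1 this is a potential of bounded degree. The function $v(E')$ is a potential of some finite degree, because $E'$ is a real combination of very ample divisors. Taking $i$ large, we see that $v(L)$ is a potential of bounded degree.

Since $a(E,X,B)=A_\omega(\ord_E)+\ord_E(P_y)+\ord_E(L)$, Theorem \ref{t-uniform} gives
$$
a(E,X,B)\ge\tau N(\ord_E),
$$
where $\tau>0$ depends only on $d,m,\nu,\epsilon$.

\medskip
\emph{Step 3. Members of $|L|_\R$.}
Let $\Delta=L+\sum\lambda_i\Div(g_i)\ge0$. The vector $(\lambda_i)$ lies in the rational polyhedron defined by
$$
\sum\lambda_i\Div(g_i)+(d+1)S\ge0.
$$
So $\Delta-L$ is a convex combination of divisors $\frac1j\Div(g)$ with $g\in H^0(X,j(d+1)S)$. By Steps 1 and 2, $v(\Delta)$ is a potential of bounded degree $\Lambda$. Lemma \ref{l-izumi} now gives
$$
\ord_E\Delta\le2e\Lambda N(\ord_E)\le\frac{2e\Lambda}{\tau}\,a(E,X,B)
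$$
for every prime divisor $E$ over $X$. Thus $(X,B+t\Delta)$ is lc for $t=\tau/(2e\Lambda)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994), 779--810.

\bibitem{Am} F. Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016), no. 14, 4418--4448.

\bibitem{B1} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019), 345--463.

\bibitem{B2} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem{BB} A. Borisov and L. Borisov, \emph{Singular toric Fano varieties}, Sb. Math. 75 (1993), 277--283.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{A refinement of Izumi's theorem}, in Valuation Theory in Interaction, Eur. Math. Soc., 2014, 55--81.

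\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{F} G. Freudenburg, \emph{Algebraic Theory of Locally Nilpotent Derivations}, 2nd ed., Springer, 2017.

\bibitem{J} X. Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristics}, arXiv:2611.32354.

\bibitem{JM} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012), 2145--2209.

\bibitem{KK} H. Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005), 833--846.

\bibitem{T} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and Tropical Geometry, Springer, 2016, 195--285.

\bibitem{X} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020), 1003--1030.

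\bibitem{Z} \emph{Zhou valuations, asymptotic jumping numbers and quasi-monomiality}, preprint, arXiv:2612.49227.

\end{thebibliography}

\end{document}
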